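\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{chunk}[equation]{}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}\newcommand{\sU}{\mathsf U}
\newcommand{\bT}{\mathbf T}\newcommand{\bG}{\mathbf G}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\length}{length}

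\begin{document}
\title{Complete intersection singularities on the eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ge5$. We prove that the Coleman--Mazur eigencurve of tame level $N$ is a local complete intersection at every point, classical or not, whose Galois representation is irreducible over $\Q(\mu_{p^\infty})$, non-scalar at $p$, and generic at the primes dividing $Np$. Nothing is assumed about the residual representation. When the point is also non-critical, its completed local ring is a universal finite slope deformation ring.

For $N=1$ the complete intersection property follows at every non-Eisenstein point, except possibly for finitely many of weight $0$ or $2$. As an application, the congruence module of a branch of the eigencurve has the same length as its adjoint Selmer group. The proof patches Hecke algebras of $p$-adic modular forms at a point of characteristic zero, and then cuts out the eigencurve by three equations.
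\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to constrain the singularities of the eigencurve. The question of its local geometry goes back to its construction by Coleman and Mazur \cite{CM}. Much is known at classical points, where arithmetic input controls the relevant Selmer groups. At a non-classical point these groups need not vanish, and smoothness is not to be expected. We show that, under explicit conditions on the Galois representation, any singularity is a complete intersection.

Fix a prime $p\ge5$, an integer $N\ge 1$ prime to $p$, and a finite extension $E/\Q_p$ with ring of integers $\cO$. Let $S$ be the set of primes dividing $Np$. Write $G_S$ for the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$, $G_\ell$ for a decomposition group at $\ell$, and $\ve$ for the cyclotomic character, of Sen weight $1$. Frobenius elements are geometric.

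Let $\cC=\cC(N)$ be the eigencurve of tame level $\Gamma_1(N)$, defined using $U_p$ and the operators $T_\ell,\langle\ell\rangle$ for $\ell\notin S$. It is a reduced curve, closed in the product of $\Gm$ with a space of pseudocharacters. A point $x$ is determined by its semisimple Galois representation $\rho_x$ and its $U_p$-eigenvalue $a_x$. We enlarge $E$ freely; the assertions below are insensitive to this.

\subsection*{Local rings of the eigencurve}
We call $\rho$ \emph{generic at $\ell$} if $\Hom_{G_\ell}(\rho,\rho\otimes\ve)=0$.

By Kisin \cite[Theorem 6.3]{Ki}, $\rho_x|_{G_p}$ has a nonzero crystalline period in $\mathrm{Fil}^0$ on which Frobenius acts by $a_x$. We call $x$ \emph{critical} if this period lies in $\mathrm{Fil}^1$. That can happen only in integral weight $k\ge2$ and slope at least $k-1$.

Suppose $\rho_x$ is absolutely irreducible and is non-scalar and generic at $p$. Let $R^{\rm fs}_x$ be the ring that represents, on Artinian local $E$-algebras with residue field $E$, the deformations of $(\rho_x,a_x)$ that are unramified outside $S$ and to which the period lifts; see \ref{ch:Z}.

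\begin{introthm}\label{th:A}
Let $x\in\cC(E)$. Assume that
\begin{enumerate}[\quad\rm(a)]
\item $\rho_x$ is absolutely irreducible on $G_{\Q(\mu_{p^\infty})}$;
\item $\rho_x(G_p)$ does not consist of scalars;
\item $\rho_x$ is generic at each $\ell\in S$.
\end{enumerate}
Then $\widehat\cO_{\cC,x}$ is a complete intersection. If $x$ is not critical, then $\widehat\cO_{\cC,x}\cong R_x^{\rm fs}$.
\end{introthm}

This is proved in \ref{ch:proofA}. Some hypotheses are necessary. The eigencurve can fail to be Gorenstein at weight one points that are Eisenstein or scalar at $p$; see \cite{BetD,BDP,BMP}. We do not decide whether (c) is necessary.

\subsection*{Tame level one}
For the curve originally studied in \cite{CM}, almost no hypotheses remain.

\begin{introthm}\label{th:B}
Let $N=1$ and let $x\in\cC(E)$ have $\rho_x$ absolutely irreducible. Exclude the finitely many points that have both weight $0$ or $2$ and $a_x\in\{\pm1,\pm p\}$. Then $\widehat\cO_{\cC,x}$ is a complete intersection. The generalized eigenspace of overconvergent cusp forms at $x$ is free of rank one over its Hecke algebra.
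\end{introthm}

We do not know whether any of the excluded points exist.

\subsection*{Congruences between Coleman families}
Let $x$ satisfy (a), (b), (c). Let $\Lambda$ be the completed local ring of weight space below $x$. Let $\mathbb I\cong E[\![X]\!]$ be the normalization of a branch of $\cC$ at $x$, and let $\fp$ be the kernel of the augmentation $\lambda\colon\widehat\cO_{\cC,x}\otimes_\Lambda\mathbb I\to\mathbb I$.

\begin{introthm}\label{th:C}
One has $\length_{\mathbb I}\bigl(\mathbb I/\lambda(\operatorname{ann}\fp)\bigr)=\length_{\mathbb I}(\fp/\fp^2)<\infty$. If $x$ is not critical, then $\fp/\fp^2\cong\Omega_{R_x^{\rm fs}/\Lambda}\otimes_{R_x^{\rm fs}}\mathbb I$.
\end{introthm}

The first module is the congruence module of the branch. The last is the dual of its finite slope adjoint Selmer group. Theorems \ref{th:B} and \ref{th:C} are proved in Section \ref{se:applications}.

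\subsection*{From Hecke algebras to the eigencurve}
The proof has two independent parts. Part 1 concerns a Hecke algebra $\T$ acting on $p$-adic cusp forms of all weights and slopes. It shows that $\T[1/p]$ is a complete intersection of dimension three at $\rho_x$ (Theorem \ref{th:hecke}).

At Taylor--Wiles levels these algebras are flat over the ring of diamond operators. Our hypotheses allow uncontrolled congruences with newforms at the auxiliary primes, so we complete at $\rho_x$ after taking an ultraproduct. That ultraproduct need not be noetherian. The main point is that its completion is nevertheless flat (Proposition \ref{pr:flat}).

Part 2 shows that $\cC$ is cut out near $x$ by three equations in $(\operatorname{Spf}\T)^{\rm rig}\times\Gm$, a space of dimension four. The equations come from a complex of $(\varphi,\Gamma)$-cohomology. At a critical point one of them factors, and one factor has to be discarded.

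\subsection*{Earlier work}
Smoothness at many classical points is due to Coleman and Mazur \cite{CM}, Kisin \cite{Ki}, Bella\"iche \cite{Be}, Bella\"iche and Dimitrov \cite{BD}, and Newton and Thorne \cite{NT}. Kisin proposed the comparison of $\cC$ with a space of finite slope deformations. See \cite{BetD} for a survey.

Patching at a prime other than the maximal ideal originates with Skinner and Wiles. It was developed by Pan \cite{P1}, and by Newton and Thorne \cite{NT} at classical points; our choice of auxiliary primes follows the latter. Scholze \cite{Sch} introduced ultrafilters into patching, and Sweeting \cite{Sw} used them in Galois cohomology. The use of $q$-expansions to identify a patched module with a ring appears in Calegari's work \cite{Cal}. Our local analysis rests on Kedlaya, Pottharst and Xiao \cite{KPX}.

\subsection*{Comparison with the literature}
Under the Taylor--Wiles hypothesis and local conditions on the residual representation, ordinary Hecke algebras are complete intersections by the method of Wiles. Under similar hypotheses so are big Hecke algebras, by B\"ockle \cite{Bo}. In the Taylor--Wiles setting Breuil, Hellmann and Schraen \cite{BHS} relate eigenvarieties of definite unitary groups to trianguline varieties, and describe the latter at generic crystalline points. Theorem \ref{th:A} requires neither a residual hypothesis nor a de Rham condition. In particular it applies to the residually reducible parts of $\cC$.

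\part{Hecke algebras of $p$-adic modular forms}

The goal of this part is Theorem \ref{th:hecke}. The eigencurve plays no role in it.

\section{Depleted forms}

\begin{chunk}\label{ch:hecke}
Set $\Gamma=\Gamma_1(N)\cap\Gamma_0(N\prod_{\ell\mid N}\ell)$. Let $Q$ be a finite set of primes $q\notin S$ with $q\equiv1\bmod p$. Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{q\in Q}(\Z/q)^\times$. Put
\[
\Gamma^0_Q=\Gamma\cap\Gamma_0\Bigl(\prod_{q\in Q}q\Bigr)\qquad\text{and}\qquad
\Gamma_Q=\Ker(\Gamma_Q^0\to\Delta_Q).
\]
For each of these groups consider Katz's $\cO$-module of $p$-adic cusp forms. A form is \emph{depleted} if its coefficient $a_n$ vanishes whenever $(n,Np)>1$. The depleted forms are the image of the idempotent $\prod_{\ell\in S}(1-V_\ell U_\ell)$. This operator preserves the level by the choice of $\Gamma$.

Let $\T$, $\T^0_Q$, $\T_Q$ be the Hecke algebras acting faithfully on depleted forms of levels $\Gamma$, $\Gamma_Q^0$, $\Gamma_Q$. They are topologically generated by the diamond operators, the $T_\ell$ for $\ell$ prime to $p$ and the level, and, in the last two cases, the $U_q$ for $q\in Q$.

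We use the following standard facts \cite{G,H}.
\begin{enumerate}[\quad\rm(1)]
\item Divided congruences of classical cusp forms are dense in the $p$-adic cusp forms.
\item The pairing $(T,f)\mapsto a_1(Tf)$ identifies each Hecke algebra with the $\cO$-dual of its space of forms. In particular the algebra is $\cO$-flat.
\item Each algebra is noetherian and profinite. It carries a continuous pseudocharacter $\tau$ of dimension two, unramified outside $S\cup Q$, with $\tau(\mathrm{Frob}_\ell)=T_\ell$. We write $\delta$ for its determinant.
\end{enumerate}
The values of $\tau$ generate $\T$ topologically. Depletion makes the anemic cuspidal Hecke algebra of level $\Gamma_1(N)$ a quotient of $\T$.
\end{chunk}

For $q\in Q$ choose a Frobenius element $\phi_q\in G_q$. Choose also an element $\iota_q$ of the inertia group that generates its maximal pro-$p$ quotient. The diamond operators $\delta(\iota_q)$ generate $\Delta_Q$. Set $y_q=\delta(\iota_q)-1$.

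\begin{lemma}\label{le:levels}
The following statements hold.
\begin{enumerate}[\quad\rm(1)]
\item $\T_Q/p^m$ is free over $(\cO/p^m)[\Delta_Q]$ for all $m$, and $\T_Q/(y_q)_{q\in Q}=\T_Q^0$.
\item $U_q$ is a unit. If $g$ lies in the Weil group at $q$ and maps to $\mathrm{Frob}_q^{\,i}$, then $\tau(g)=U_q^i+\delta(g)U_q^{-i}$.
\item There is a surjection, compatible with $\tau$,
\[
\pi\colon\T_Q^0\longrightarrow\T'_Q=\T[U_q:q\in Q]/\bigl(U_q^2-\tau(\phi_q)U_q+\delta(\phi_q)\bigr).
\]
Its kernel is annihilated by $z=\prod_{q\in Q}\bigl(qU_q^2-\delta(\phi_q)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cusp forms modulo $p^m$ are the sections of the ideal of cusps on the Igusa tower. The layers of this tower have affine coarse spaces and stabilizers of order prime to $p$. The tower for $\Gamma_Q$ is an \'etale $\Delta_Q$-torsor over that for $\Gamma_Q^0$, cusps included. So the forms of level $\Gamma_Q$ are a flat $(\cO/p^m)[\Delta_Q]$-module, whose invariants are the forms of level $\Gamma^0_Q$.

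The same holds for the direct summand of depleted forms. The group ring is Artinian, local and self-dual, so flat modules over it are free and have free duals. Now use \ref{ch:hecke}(2).

(2) Local-global compatibility at $q$ gives $U_q^2-\tau(\phi_q)U_q+\delta(\phi_q)=0$, and the stated identity, on classical forms. Both extend by density.

(3) By Atkin--Lehner theory, the algebra acting on the forms that are old at every $q\in Q$ is $\T'_Q$. This defines $\pi$. The operator $qU_q^2-\delta(\phi_q)$ kills $q$-new classical forms. Hence $z$ maps classical forms to forms that are old at every $q\in Q$, and $z\Ker\pi=0$ by density.
\end{proof}

\section{Taylor--Wiles primes}

For the rest of this part, $\rho\colon G_S\to\GL_2(\cO)$ is attached to an $\cO$-valued point of the Hecke algebra of $p$-adic cusp forms of level $\Gamma_1(N)$. Let $\lambda\colon\T\to\cO$ be the resulting map. We assume that $\rho$ satisfies (a) and (c) of Theorem \ref{th:A}.

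\begin{chunk}\label{ch:selmer}
Let $\ad=M_2(E)$ with the adjoint action, and let $\mathcal S\subseteq H^1(G_S,\ad(1))$ be the classes that are locally trivial at $S$. By (c) and local duality, $H^2(G_\ell,\ad)=0$ for $\ell\in S$. So $H^2(G_S,\ad)$ is dual to $\mathcal S$, by Poitou--Tate duality. Put $r=\dim\mathcal S$. Since $\rho$ is odd, the Euler characteristic formula gives
\[
\dim H^1(G_S,\ad)=r+3.
\]
\end{chunk}

\begin{lemma}\label{le:sigma}
After enlarging $E$, there are $\sigma_1,\dots,\sigma_r\in\Ker\ve\subseteq G_S$ with the following properties. Each $\rho(\sigma_i)$ has distinct eigenvalues $\alpha_i,\beta_i\in E$. If $e_i$ is the projector onto the $\beta_i$-eigenspace, then
\[
\mathcal S\longrightarrow E^r,\qquad b\longmapsto\bigl(\tr(e_i\,b(\sigma_i))\bigr)_i
\]
is bijective.
\end{lemma}

\begin{proof}
Enlarge $E$ so that it contains all eigenvalues of $\rho$. The displayed functionals vanish on coboundaries. It suffices to show that each nonzero class $b$ is detected by one functional of this form.

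Let $K$ be the kernel of $\rho\oplus\ve$. We first check that $\ad(1)$ has no nonzero invariants under an open normal subgroup $G'$. Otherwise $\rho|_{G'}=\chi_1\oplus\chi_2$ with $\chi_1=\chi_2\ve$. As $\rho$ is irreducible, conjugation interchanges $\chi_1$ and $\chi_2$. Then $\ve^2=1$ on $G'$, which is absurd.

The Lie algebra of $G_S/K$ is reductive, and it acts semisimply on $\ad(1)$ without invariants. Lazard's comparison with Lie algebra cohomology gives $H^1(G_S/K,\ad(1))=0$. Thus $b(K)\ne0$.

Suppose that all the functionals kill $b$. Comparing $\sigma$ with $k\sigma$ for $k\in K$ gives $\tr(e\,b(K))=0$ for every eigenprojector $e$ of an element of $\rho(\Ker\ve)$ with distinct eigenvalues. The span of these projectors contains $\rho(\Ker\ve)$. Indeed, either every element of this irreducible group is semisimple, or its Zariski closure contains $\mathrm{SL}_2$ and the elements with distinct eigenvalues are Zariski dense. By (a) the span is therefore $M_2(E)$. So $b(K)=0$, a contradiction.
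\end{proof}

\begin{chunk}\label{ch:ultra}
By Chebotarev's theorem, choose sets $Q_n=\{q_{1,n},\dots,q_{r,n}\}$ of primes outside $S$ such that $q_{i,n}\equiv1\bmod p^n$ and $\phi_{q_{i,n}}\to\sigma_i$ in $G_S$.

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits, and the phrase ``almost all $n$'', refer to it. Let $\bG$ be the ultrapower of $G_\Q$. Taking limits defines a homomorphism $\bG\to G_S$, through which we view functions on $G_S$ as functions on $\bG$. Write $\phi_i,\iota_i\in\bG$ for the classes of $(\phi_{q_{i,n}})_n$ and $(\iota_{q_{i,n}})_n$.

Let $c$ be a function from $\bG$ to a finite dimensional $E$-vector space. We call $c$ \emph{admissible} if it takes values in a lattice $L$ and, for each $m$, there are continuous functions $c_{n,m}\colon G_{S\cup Q_n}\to L/p^m$ such that
\[
c(g)\bmod p^m=\lim_n c_{n,m}(g_n)\qquad\text{for all }g=(g_n)\in\bG.
\]
Continuous functions on $G_S$ are admissible. So are linear combinations, products and translates of admissible functions.
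\end{chunk}

\begin{lemma}\label{le:reciprocity}
Let $c\colon\bG\to\ad$ be an admissible cocycle. Then $c(\iota_i)$ commutes with $\rho(\sigma_i)$. If $c(\iota_i)\in Ee_i$ for all $i$, then $c$ comes from a continuous cocycle on $G_S$. In particular $c(\iota_i)=0$ in that case.
\end{lemma}

\begin{proof}
Take $L$ to be Galois stable, and fix $m$. For almost all $n$ the function $c_{n,m}$ is a cocycle. Otherwise a sequence of pairs violating the cocycle identity would give a pair in $\bG$ violating it.

The restriction of $c_{n,m}$ to inertia at $q_{i,n}$ is then a Frobenius-equivariant homomorphism. As $q_{i,n}\to1$ in $\Z_p$, the first assertion follows.

Now write $c(\iota_i)=c_ie_i$, and let $b\in\mathcal S$. After scaling, $b$ is a class with coefficients in $L^*(1)$ that is locally trivial at $S$. The local invariants of $c_{n,m}\cup b$ sum to zero, and they vanish outside $Q_n$. At $q\in Q_n$ the class $b$ is unramified, so the invariant is $\tr(c_{n,m}(\iota_q)b(\phi_q))$ times a unit depending only on $\iota_q$. Passing to the limit gives
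\[
\sum_{i=1}^r u_i\,c_i\tr(e_i\,b(\sigma_i))=0,
\]
with units $u_i$ independent of $b$. By Lemma \ref{le:sigma}, every $c_i$ is zero.

Thus $c_{n,m}$ factors through $G_S$ for almost all $n$. There are only finitely many continuous cocycles $G_S\to L/p^m$, so $c_{n,m}$ is the same one for almost all $n$. The limit over $m$ is the required cocycle.
\end{proof}

\section{Patching}

Let $R_\rho$ be the universal deformation ring of $\rho\colon G_S\to\GL_2(E)$. Let $\widehat\T$ be the completion of $\T[1/p]$ at $\lambda$. There is a natural surjection $R_\rho\to\widehat\T$.

\begin{theorem}\label{th:hecke}
The map $R_\rho\to\widehat\T$ is an isomorphism of complete intersections of dimension three.
\end{theorem}

The proof is given at the end of the section.

\begin{chunk}\label{ch:patch}
Let $\cO^*$ be the ultrapower of $\cO$. It is a valuation ring, so torsion-free $\cO^*$-modules are flat. Taking limits defines a map $\cO^*\to E$. For a sequence of $\cO$-modules $M_n$ with ultraproduct $M^*$, set
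\[
\sU(M_n)=M^*\otimes_{\cO^*}E.
\]
This functor is right exact. It sends a constant sequence with finitely generated value $M$ to $M[1/p]$. Also $\sU(M_n)=\sU(M_n/p^{m_n})$ whenever $m_n\to\infty$.

Write $\T_n=\T_{Q_n}$ and $\T_n'=\T'_{Q_n}$. Write $y_i,U_i$ for $y_{q_{i,n}},U_{q_{i,n}}$. For large $n$, Hensel's lemma extends $\lambda$ to $\lambda_n\colon\T_n\to\T_n'\to\cO$ with $\lambda_n(U_i)\to\alpha_i$. Then
\[
\lambda_n(z)\longrightarrow\prod_i\alpha_i(\alpha_i-\beta_i)\ne0.
\]
Choose $g_1,\dots,g_s\in G_\Q$ so that the elements $w_b=\tau(g_b)-\tr\rho(g_b)$ generate $I=\Ker\lambda$. Let $J_n\subset\T_n$ be the ideal generated by
\begin{equation}\label{eq:gens}
w_b,\qquad y_i,\qquad U_i-\lambda_n(U_i),\qquad z-\lambda_n(z).
\end{equation}
The number of these generators is independent of $n$.

One has $\T_n'/J_n\T_n'=\cO$. By Lemma \ref{le:levels}(3), the kernel of $\T_n/J_n\to\cO$ is killed by $\lambda_n(z)$. Hence there is an integer $e$ such that
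\begin{equation}\label{eq:bound}
p^e\,\T_n\subseteq\cO+J_n\qquad\text{for all large }n.
\end{equation}

Set $A_j=E[y_1,\dots,y_r]/(y)^j$ and $\bT_j=\sU(\T_n/(y)^j)$. The elements \eqref{eq:gens} generate an ideal $J$ of $\bT_j$ with quotient $E$. Let $B_j$ be the $J$-adic completion of $\bT_j$, and put $B=\varprojlim_j B_j$. As $J$ is finitely generated, $B$ is a complete noetherian local $E[\![y_1,\dots,y_r]\!]$-algebra. Moreover
\[
B/(y)^j=B_j\qquad\text{and}\qquad B/\fm_B^{\,a}=\sU(\T_n/J_n^a).
\]
The pseudocharacters of the $\T_n$ induce a pseudocharacter $\tau\colon\bG\to B$.
\end{chunk}

\begin{proposition}\label{pr:flat}
The ring $B$ is flat over $E[\![y_1,\dots,y_r]\!]$, and $B/(y)=\widehat\T$. Modulo $(y)$, the pseudocharacter $\tau$ is the one that comes from $G_S\to\widehat\T$.
\end{proposition}

\begin{proof}
Fix $j$. There are $m_n\to\infty$ such that $\cO[\Delta_{Q_n}]/(p^{m_n},(y)^j)=(\cO/p^{m_n})[y]/(y)^j$. By Lemma \ref{le:levels}(1), $\T_n/(p^{m_n},(y)^j)$ is free over this ring. Applying $\sU$ shows that $\bT_j$ is free over $A_j$.

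To pass to the completion we use derived completion \cite[Tag 091N]{St}. For an ideal with generators $f_1,\dots,f_d$, this is the derived limit of the Koszul complexes $K(f_1^a,\dots,f_d^a;-)$. It preserves exact triangles. On finite modules over noetherian rings it is the usual completion.

\smallskip\noindent\emph{Claim.} The derived $J$-completion of $\bT_1$ is $\widehat\T$, in degree zero.
\smallskip

Let $K=K(w_1^a,\dots,w_s^a;\T)$. Its terms are $\cO$-flat. Its homology is finite over $\T$ and killed by a power of $I$, hence finite over $\cO$. So the natural map from $K\otimes_\cO\cO^*$ to the ultrapower $K^*$ is a quasi-isomorphism. Both are bounded complexes of flat $\cO^*$-modules. Tensoring with $E$ shows that $K[1/p]\to\sU(K)$ is a quasi-isomorphism. Therefore the derived $I$-completion of $\sU(\T)$ is $\widehat\T$.

The ring $\sU(\T_n')$ is finite free over $\sU(\T)$. Its derived $I$-completion is thus
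\[
\widehat\T[U_1,\dots,U_r]/\bigl(U_i^2-\tau(\sigma_i)U_i+\delta(\sigma_i)\bigr).
\]
Since $\alpha_i\ne\beta_i$, this is a product of copies of $\widehat\T$. Completing at $J$ selects one of them.

Finally, the kernel of $\bT_1\to\sU(\T'_n)$ is killed by $z$, which is a unit modulo $J$. So its derived completion is zero. This proves the claim.

Let $L$ be an $A_j$-module of finite length. Then $\bT_j\otimes_{A_j}L$ is a successive extension of copies of $\bT_1$. By the claim, its derived completion lies in degree zero and is an exact functor of $L$. Hence the derived completion of $\bT_j$ is a flat $A_j$-algebra whose reduction modulo $(y)$ is $\widehat\T$. It is therefore noetherian and complete, and so equals $B_j$. The local criterion for flatness now applies to $B$.

For the last assertion, the class of $(\tau(g_n))_n$ in $\sU(\T/I^a)=(\T/I^a)[1/p]$ is its limit. By continuity this is $\tau(\lim g_n)$.
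\end{proof}

\begin{lemma}\label{le:small}
Let $A$ be an Artinian local $E$-algebra with residue field $E$, and let $\fn\subseteq\fm_A$ be an ideal with $\fm_A\fn=0$. Let $h\colon B\to A$ be a local $E$-algebra map. Suppose that $h\circ\tau\equiv\tr\rho'\bmod\fn$ for some continuous lift $\rho'\colon G_S\to\GL_2(A)$ of $\rho$. Then $h(y_i)=0$ for all $i$, and $h\circ\tau$ is the trace of a continuous lift of $\rho$ on $G_S$.
\end{lemma}

\begin{proof}
We first show that $h\circ\tau$ is admissible. The map $h$ factors through $\sU(M_n)$, where $M_n=\T_n/J_n^a$ for some $a$. By \eqref{eq:bound}, $p^{ae}M_n$ lies in the $\cO$-span of the monomials of degree less than $a$ in the elements \eqref{eq:gens}. So it is a direct sum of a bounded number of cyclic $\cO$-modules.

Multiplication by $p^{ae}$ is a continuous surjection $M_n\to p^{ae}M_n$, and it becomes bijective after applying $\sU$. The coordinates on $\sU(p^{ae}M_n)$ are the limits of the projections to those cyclic summands whose lengths tend to infinity. This gives admissibility.

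By the theorem of Nyssen and Rouquier \cite{Ro}, $h\circ\tau$ is the trace of a lift $\rho_h\colon\bG\to\GL_2(A)$ of $\rho$. After conjugating, $\rho_h\equiv\rho'\bmod\fn$. Choose $\gamma_1,\dots,\gamma_4\in G_\Q$ whose images under $\rho$ form a basis of $M_2(E)$. The entries of $\rho_h(g)$ are fixed $A$-linear combinations of the $h\tau(g\gamma_k)$, so $\rho_h$ is admissible. Thus
\[
\rho_h=(1+c)\rho'
\]
for an admissible cocycle $c\colon\bG\to\ad\otimes_E\fn$.

Taking determinants at $\iota_i$ gives $h(y_i)=\tr c(\iota_i)\in\fn$. Lemma \ref{le:levels}(2) gives
\[
\tau(\iota_i\phi_i)-\tau(\phi_i)=y_i\,\delta(\phi_i)U_i^{-1}.
\]
Hence $\tr(c(\iota_i)\rho(\sigma_i))=h(y_i)\beta_i$. Since $c(\iota_i)$ commutes with $\rho(\sigma_i)$, these two traces force $c(\iota_i)=h(y_i)e_i$. Apply Lemma \ref{le:reciprocity} to the components of $c$ in a basis of $\fn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hecke}]
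Apply Lemma \ref{le:small} with $A=E[\epsilon]/(\epsilon^2)$ and $\rho'=\rho$. It attaches a class in $H^1(G_S,\ad)$, linearly, to each tangent vector $h$ of $B$. If that class is zero, then $h\circ\tau=\tr\rho$. As $\alpha_i$ is a simple root of the quadratic equation for $U_i$, the map $h$ then kills all the elements \eqref{eq:gens}. So by \ref{ch:selmer} the embedding dimension of $B$ is at most $r+3$.

The infinite fern shows that each irreducible component of the big Hecke algebra of level $\Gamma_1(N)$ has Krull dimension at least four \cite[Corollary 2.28]{E2}. Hence $\dim\widehat\T\ge3$. Proposition \ref{pr:flat} gives
\[
\dim B=r+\dim\widehat\T\ge r+3.
\]
So $B$ is a power series ring in $r+3$ variables, and $\widehat\T=B/(y)$ is a complete intersection of dimension three.

Every tangent vector of $B$ kills the $y_i$. Thus $\widehat\T$ has embedding dimension $r+3$, as does $R_\rho$. The kernel $\mathfrak k$ of $R_\rho\to\widehat\T$ therefore lies in $\fm_{R_\rho}^2$.

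Suppose $\mathfrak k\ne0$. Choose an Artinian quotient $A$ of $R_\rho/\fm_{R_\rho}\mathfrak k$ in which the image $\fn$ of $\mathfrak k$ is nonzero. Lift $B\to\widehat\T\to A/\fn$ to a map $h\colon B\to A$. By Lemma \ref{le:small}, $h$ factors through $\widehat\T$.

The composite $R_\rho\to\widehat\T\to A$ and the quotient map $R_\rho\to A$ agree modulo $\fn$. They therefore differ by a derivation into $\fn$, which vanishes on $\fm_{R_\rho}^2\supseteq\mathfrak k$. So the quotient map kills $\mathfrak k$, a contradiction.
\end{proof}

\part{The eigencurve}

We now find equations for $\cC$ in the product of $\Gm$ with the generic fibre of $\T$.

\section{Crystalline periods}

\begin{chunk}\label{ch:Z}
Let $U$ be an affinoid over $E$, let $V$ be a family of two-dimensional representations of $G_p$ over $U$, and let $a$ be an invertible function on $U$. Write $\cR$ for the Robba ring, $t\in\cR$ for Fontaine's period, and $\mu_a$ for the unramified character of $\Q_p^\times$ with $\mu_a(p)=a$. Put
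\[
D=D_{\rm rig}(V)\otimes\cR(\mu_a^{-1}).
\]
A \emph{period} at $u\in U$ is a nonzero element of $H^0(D_u)=\mathrm{Fil}^0D_{\rm cris}(V_u)^{\varphi=a(u)}$. It defines an embedding $\cR\to D_u$. The saturation of the image is $t^{-j}\cR$ for some $j\ge0$, and then $-j$ is a Sen weight of $V_u$. The period is \emph{saturated} if $j=0$, that is, if it is not in $\mathrm{Fil}^1$.

We use the following results of Liu \cite{Liu} and of Kedlaya, Pottharst and Xiao \cite[\S4.4]{KPX}.
\begin{enumerate}[\quad\rm(1)]
\item $R\Gamma(t^iD)$ is perfect of amplitude $[0,2]$ and commutes with base change.
\item At each point its Euler characteristic is $-2$, and $H^2(t^iD_u)$ is dual to $\Hom(t^iD_u,\cR(\ve))$.
\item $t^iD_u/t^{i+1}D_u$ has no $H^2$. Its $H^0$ and $H^1$ both have the dimension of the eigenspace of the Sen operator for the eigenvalue $-i$.
\end{enumerate}

Let $Z\subseteq U$ be the closed subspace defined by the zeroth Fitting ideal of $H^0(R\Gamma(D)^\vee)$. Its formation commutes with base change, and its points are those that have a period. Suppose $\dim H^0(D_u)=1$. Near $u$, the space $Z$ is then the zero scheme of the first differential in a minimal model of $R\Gamma(D)$. So an Artinian thickening of $u$ lies in $Z$ exactly when the period lifts to it. This constructs $R_x^{\rm fs}$.
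\end{chunk}

\begin{proposition}\label{pr:three}
Let $x\in U(E)$ have a period. Assume that $V_x$ is non-scalar and generic, and that $0$ is one of its Sen weights. After shrinking $U$ around $x$, there is a closed subspace $Y\subseteq Z$, defined in $U$ by three equations, with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item At every point of $Y$, one of the Sen weights is $0$.
\item If $u\in Z$ has no negative integer as a Sen weight, then $Y=Z$ near $u$.
\item If the period at $x$ is saturated, then $Y=Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose there were two independent periods at $x$. Then $V_x$ would be crystalline with scalar Frobenius. Weak admissibility would force its weights to be equal, so $V_x$ would be scalar. Hence $\dim H^0(D_x)=1$.

Let $t^{-j}\cR\subseteq D_x$ be the saturation of the period. For $0\le i\le j$ there is an inclusion
\[
\Hom(t^iD_x,\cR(\ve))=\Hom(D_x,t^{-i}\cR(\ve))\subseteq\Hom(D_x,D_x(\ve)).
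\]
The last group is zero by genericity. Thus $H^2(t^iD_x)=0$ for these $i$. In particular, near $x$,
\[
R\Gamma(D)\simeq\bigl[\cO_U\xrightarrow{(f_1,f_2,f_3)}\cO_U^3\bigr],
\]
and $Z$ is defined by $f_1,f_2,f_3$.

Suppose $j=0$, and set $Y=Z$. Represent $R\Gamma(D)\to R\Gamma(D/tD)$ by a map of minimal complexes. Its degree zero component is nonzero at $x$, hence nowhere zero after shrinking $U$. All periods on $Z$ are then saturated, which gives (1).

Suppose $j>0$. The Sen weights at $x$ are $0$ and $-j$. Shrink $U$ so that none of $-1,\dots,1-j$ is a Sen weight at any point. By \ref{ch:Z}(3) we may assume that
\[
R\Gamma(D/t^jD)\simeq\bigl[\cO_U\xrightarrow{\ s\ }\cO_U\bigr],
\]
where $s$ vanishes exactly at the points having $0$ as a Sen weight.

Represent $R\Gamma(D)\to R\Gamma(D/t^jD)$ by a map between these two complexes, and call its degree zero component $g$. The degree one component is surjective at $x$, because $H^2(t^jD_x)=0$. After changing the basis of $\cO_U^3$, it is the first coordinate. Then
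\[
f_1=gs.
\]
Define $Y$ by $s=f_2=f_3=0$. It lies in $Z$ and satisfies (1).

If $u\in Z$ and $g(u)=0$, then the period at $u$ lies in $t^jD_u$. So a negative integer is a Sen weight at $u$. At the points considered in (2) the function $g$ is therefore a unit, and $Y=Z$ nearby.
\end{proof}

\section{Equations for the eigencurve}

\begin{chunk}\label{ch:inputs}
We need three known theorems.
\begin{enumerate}[\quad\rm(1)]
\item Let $\rho$ be absolutely irreducible, attached to a point of $\T[1/p]$, and trianguline at $p$. Then $\rho\cong\rho_v\otimes\psi$ for a continuous character $\psi$ and a point $v$ of $\cC(N')$, for some $N'$.
\item If $f$ is a $p$-ordinary newform of weight two without complex multiplication, then $\rho_f|_{G_p}$ is indecomposable.
\item If $f$ is a newform of weight at least two and $\rho_f$ is irreducible on $G_{\Q(\mu_{p^\infty})}$, then $H^1_f(\Q,\ad\rho_f)=0$.
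\end{enumerate}
Statement (2) is due to Zhao \cite{Z}, and (3) to Newton and Thorne \cite{NT}.

Statement (1) combines several results. By Pan \cite[\S6.3]{P2}, who uses \cite{PT}, the $\rho$-eigenspace in the completed cohomology of modular curves is nonzero. Its irreducible constituents are the $p$-adic Langlands correspondent of $\rho|_{G_p}$ if the latter is irreducible. Otherwise they are constituents of unitary principal series. For trianguline $\rho|_{G_p}$ these have nonzero Jacquet modules \cite{Cz}. So $\rho$ lies on Emerton's eigensurface, which consists of the twists of the eigencurve \cite[\S\S7.5--7.6]{E1}.

We also use that every irreducible component of $\cC(N')$ maps onto all but finitely many points of a component of weight space \cite{CM}. Consequently each component has a Zariski dense set of classical points that come from level prime to $p$ and have weight $k$ and slope less than $(k-2)/2$. We call these \emph{good} points.
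\end{chunk}

\begin{theorem}\label{th:equations}
Let $x\in\cC(E)$. Assume that $\rho_x$ is absolutely irreducible, and non-scalar and generic at $p$. Assume also that the completion $\widehat\T$ of $\T[1/p]$ at $\rho_x$ is a complete intersection of dimension three. Then $\widehat\cO_{\cC,x}$ is the quotient of $\widehat\T[\![a-a_x]\!]$ by the three equations of Proposition \ref{pr:three}, and these form a regular sequence.
\end{theorem}

\begin{proof}
Choose an affinoid neighbourhood $U$ of $x$ in $(\operatorname{Spf}\T)^{\rm rig}\times\Gm$ on which $\tau$ is the trace of a family of absolutely irreducible representations \cite[Lemma 4.3.7]{BC}. Let $Y\subseteq Z\subseteq U$ be as in Proposition \ref{pr:three}. Shrink $U$ so that every irreducible component of $Y$ contains $x$. As $\widehat\cO_{U,x}$ is a complete intersection of dimension four, each component has dimension at least one.

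\smallskip\noindent\emph{Step 1: $\cC\cap U\subseteq Y$.}
Every point of $\cC$ has a period and has $0$ as a Sen weight. By Proposition \ref{pr:three}(2), the points whose other Sen weight is not an integer lie in $Y$. They are Zariski dense in the reduced space $\cC\cap U$.

\smallskip\noindent\emph{Step 2: all but countably many points of $Y$ lie on some $\cC(N')$.}
Let $u\in Y$. Its period makes $\rho_u$ trianguline, so $\rho_u\cong\rho_v\otimes\psi$ by \ref{ch:inputs}(1).

A given $v$ accounts for only countably many $u$. Indeed, Proposition \ref{pr:three}(1) leaves at most two choices for the Sen weight of $\psi$. There are countably many characters of a given weight, and each $\rho_u$ allows at most two values of $a$.

The eigencurves have only countably many points with integral Sen weights. So we may assume that the nonzero Sen weight of $\rho_u$ is not an integer. Then $D_{\rm rig}(\rho_u|_{G_p})$ has saturated submodules $\cR(\mu_{a_u})$ and $\cR(\mu_{a_v}\psi_p)$.

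Suppose these submodules coincide. Then $\psi$ is unramified at $p$, hence is a Dirichlet character of conductor prime to $p$. The point $u$ is the twist of $v$ by $\psi$, and so lies on an eigencurve.

Suppose they differ. The first then maps nontrivially to the quotient by the second. That quotient has an integral Sen weight, which must be $0$, so the map is an isomorphism. Thus $\rho_u|_{G_p}$ is a sum of two characters, and $v$ is ordinary with $\rho_v|_{G_p}$ split.

On an ordinary component without complex multiplication, splitting is a Zariski closed condition on the irreducible locus where the two characters differ. It fails in weight two, by \ref{ch:inputs}(2). So such components contribute only countably many $v$.

If $v$ lies on a component with complex multiplication, then $\rho_u$ is induced from a character of an imaginary quadratic field in which $p$ splits. At one prime above $p$ this character is the unramified character $\mu_{a_u}$. Hence $u$ lies on a Hida family of theta series.

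\smallskip\noindent\emph{Step 3: $Y$ and $\cC\cap U$ have the same points.}
Let $W$ be an irreducible component of $Y$. An irreducible affinoid of positive dimension is not a countable union of proper Zariski closed subsets, by Noether normalization and Baire's theorem. So Step 2 puts $W$ in one irreducible component $\cC'$ of some $\cC(N')$. In particular $\dim W=1$.

The pseudocharacter on $\cC'$ is unramified outside $S$, since this is true on $W$. Let $\ell\mid N$. The semisimplified restriction to inertia at $\ell$ is constant in connected families. It is therefore the same on $\cC'$ as on a component of $\cC$ through $x$.

For a two-dimensional representation of $G_\ell$, this restriction determines the conductor exponent unless it is trivial. When it is trivial the exponent is at most one. Hence the good points of $\cC'$ have conductor dividing $N$. They lie on $\cC$, and so $\cC'\subseteq\cC$.

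\smallskip\noindent\emph{Step 4: $Y$ is reduced at $x$.}
Since $\dim Y=1$, its three equations form a regular sequence in $\widehat\cO_{U,x}$. So $Y$ is Cohen--Macaulay at $x$. It suffices to find a smooth point of $Y$ on each component $W$.

Let $\cC'\subseteq\cC$ be the component containing $W$. The spaces $Z$ glue to a closed subspace of the absolutely irreducible locus of $(\operatorname{Spf}\T)^{\rm rig}\times\Gm$. It contains the absolutely irreducible locus of $\cC'$, which is Zariski open and dense in $\cC'$.

Consider a good point $v$ of that locus. Its newform has level prime to $p$, so it has no complex multiplication by a subfield of $\Q(\mu_{p^\infty})$. Thus \ref{ch:inputs}(3) applies to it.

A tangent vector to $Z$ at $v$ is a first order deformation to which the saturated period lifts. One of its Sen weights is constant. If the other is constant too, then the deformation is crystalline at $p$, because the refinement is regular and non-critical \cite[Theorem 2.5.1]{BC}. At $\ell\ne p$ one has $H^1=H^1_f$ for $\ad\rho_v$, by genericity of cusp forms. So the deformation of $\rho_v$ is trivial, by \ref{ch:inputs}(3). The deformation of $a_v$ is then trivial, as $a_v$ is a simple Frobenius eigenvalue.

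The tangent space of $Z$ at $v$ therefore has dimension at most one. By semicontinuity, the same holds on a dense Zariski open subset of $\cC'$. That subset contains a point of $W$ with a non-integral Sen weight. There $Y=Z$ locally, so $Y$ is smooth at that point.

\smallskip
By Steps 1, 3 and 4, the spaces $Y$ and $\cC$ coincide near $x$.
\end{proof}

\begin{chunk}\label{ch:proofA}
\emph{Proof of Theorem \ref{th:A}.}
As $\rho_x$ is irreducible, $x$ lies on the cuspidal eigencurve. So it defines a point of the Hecke algebra of $p$-adic cusp forms of level $\Gamma_1(N)$. Theorem \ref{th:hecke} supplies the hypothesis on $\widehat\T$ in Theorem \ref{th:equations}. Hence $\widehat\cO_{\cC,x}$ is a complete intersection.

If $x$ is not critical, then $Y=Z$ by Proposition \ref{pr:three}(3). Since $\widehat\T=R_\rho$, the completed local ring of $Z$ at $x$ is $R^{\rm fs}_x$, by \ref{ch:Z}. \qed
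\end{chunk}

\section{Applications}\label{se:applications}

\begin{proof}[Proof of Theorem \ref{th:B}]
We examine the hypotheses of Theorem \ref{th:A}.

If $\rho_x|_{G_p}$ were scalar, then its period and its Sen weight $0$ would make it unramified. Then $\rho_x$ would be unramified at all primes, which is impossible. So (b) holds.

If (c) fails, then $\rho_x|_{G_p}$ is an extension of $\chi\ve$ by a character $\chi$. The period shows that $\chi$ is crystalline. The character $\det\rho_x$ is then crystalline at $p$ and unramified elsewhere, so it is a power of $\ve$. As $0$ is a Sen weight, $\chi$ is $\mu_{\pm1}$ or $\mu_{\pm1}\ve^{-1}$. Thus $x$ is one of the excluded points.

If (a) fails, then $\rho_x$ is induced from the quadratic subfield $K$ of $\Q(\mu_p)$. Twisting the period by the character of $K$ gives a second, independent period over $K\otimes\Q_p$. So $\rho_x$ is de Rham, with Sen weights $0$ and $1-k$ for some $k\ge1$, and $x$ has slope $(k-1)/2$. The inducing character is therefore algebraic. Hence $x$ is the classical point of a theta series of weight $k$ that is new at $p$.

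In this last case $\cC$ is smooth at $x$. For $k\ge2$ the slope is less than $k-1$, so the generalized eigenspace is classical \cite{Col}. It is then one-dimensional, and the weight map is \'etale at $x$. For $k=1$ the restriction $\rho_x|_{G_p}$ is a sum of two distinct characters, and smoothness is the main theorem of \cite{BD}.

In all other cases Theorem \ref{th:A} applies. So $\widehat\cO_{\cC,x}$ is a complete intersection.

When $N=1$, the $q$-expansion pairing identifies the generalized eigenspace with the $E$-dual of $\widehat\cO_{\cC,x}/\fm_\Lambda\widehat\cO_{\cC,x}$. This Artinian ring is a complete intersection, hence Gorenstein. So its dual is free of rank one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
The ring $\widehat\cO_{\cC,x}$ is reduced, and finite and flat over $\Lambda$. By Theorem \ref{th:A} its closed fibre is a complete intersection. So $\widehat\cO_{\cC,x}\otimes_\Lambda\mathbb I$ is a finite flat complete intersection over $\mathbb I$, with \'etale generic fibre.

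By Tate's theorem \cite{dSRS}, $\lambda(\operatorname{ann}\f p)$ is the Fitting ideal of the torsion module $\fp/\fp^2$. This gives the equality of lengths. Finally $\fp/\fp^2\cong\Omega_{\widehat\cO_{\cC,x}/\Lambda}\otimes\mathbb I$, and the second part of Theorem \ref{th:A} gives the last assertion.
\end{proof}

\end{document}
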